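\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[3]
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\dk}{\frac{\mathrm{d}\kappa}{\kappa}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Wang's boundary area conjecture in large dimensions]{The sharp boundary area bound for manifolds of large dimension with nonnegative Ricci curvature and strictly convex boundary}
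\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Wang's boundary area conjecture (J. Geom. Anal. \textbf{31}, 2021) in all but finitely many dimensions. There is an absolute constant $n_0$ such that a compact manifold of dimension $n\geq n_0$, with nonnegative Ricci curvature and boundary principal curvatures at least one, has boundary area at most $|\mathbb{S}^{n-1}|$. Equality holds only for the Euclidean unit ball.

This inequality was proposed as a consequence of a Liouville-type conjecture for harmonic functions, which is now known to be false. Our proof uses instead an entropy formula for a Bessel-type mixture of heat kernels, averaged over the gradient lines of the torsion function.
\end{abstract}
\maketitle

\section{Introduction}
Bishop's theorem bounds the volume of a closed manifold with positive Ricci curvature. Wang asked for a counterpart in which the positivity is carried by the second fundamental form $\Pi$ of the boundary \cite[Conjecture 2]{Wan21}. All manifolds below are smooth and connected, with nonempty boundary.

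\begin{conjecture}[Wang, \cite{Wan21}]\label{conj}
Let $(M^n,g)$ be a compact Riemannian manifold with $\Ric\geq0$ and $\Pi\geq1$ on $\partial M$. Then $|\partial M|\leq|\mathbb{S}^{n-1}|$.
\end{conjecture}

Wang derived this statement from a conjectural Liouville theorem: outside the conformal case on the ball, positive solutions of
\begin{align}\label{eq.Liouville}
\begin{cases}
\Delta u=0&\text{in }M,\\
\frac{\partial u}{\partial\nu}+\lambda u=u^q&\text{on }\partial M,
\end{cases}
\qquad 1<q\leq\frac{n}{n-2},\quad 0<\lambda\leq\frac1{q-1},
\end{align}
should be constant. Gu-Li \cite{GL25} proved this on $\mathbb{B}^n$. Some ranges of the parameters were obtained by Guo-Hang-Wang \cite{GHW21} under nonnegative sectional curvature, and by Cai \cite{Cai25} under nonnegative Ricci curvature and on warped products.

The Liouville conjecture was meant to give three sharp inequalities: a Sobolev trace inequality, Escobar's bound $\sigma_1\geq1$ for the first Steklov eigenvalue, and Conjecture \ref{conj}. Sun-Wang-Wang \cite{SWW26} found examples with $\sigma_1<1$ for every $n\geq3$ (see also \cite{GH26}), so the first two are false. Jiang-Sun \cite{JS26} showed that uniqueness for \eqref{eq.Liouville} fails even on convex Euclidean domains. Of the three inequalities, only the area bound survives. It is elementary for $n=2$, and the cases with $n\geq3$ that we know from the literature are the following.

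\begin{theorem}[Wang, \cite{Wan21}]\label{thm.Wang}
Conjecture \ref{conj} holds if $n=3$, and it holds if $\mathrm{Sec}\geq0$.
\end{theorem}

The first case rests on Hersch's inequality for two-spheres. The second follows from the Gauss equation and Bishop's theorem on $\partial M$. Under the Ricci hypothesis alone, the Gauss equation gives no lower bound for the curvature of $\partial M$.

Our main result settles the conjecture in all sufficiently large dimensions, with rigidity and a remainder term.

\begin{theorem}\label{thm.main}
There are absolute constants $n_0$ and $c>0$ with the following property. Let $(M^n,g)$, $n\geq n_0$, be a compact Riemannian manifold with $\Ric\geq0$ and $\Pi\geq1$ on $\partial M$. Then $\delta:=1-n|M|/|\partial M|$ is nonnegative, and
\begin{align*}
|\partial M|\leq e^{-cn\delta}\,|\mathbb{S}^{n-1}|.
\end{align*}
In particular, $|\partial M|\leq|\mathbb{S}^{n-1}|$ and $|M|\leq|\mathbb{B}^n|$. Equality in either of these holds if and only if $(M,g)$ is isometric to $\mathbb{B}^n$.
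\end{theorem}

\begin{remark}
The constant $n_0$ could be computed from the proof, but our estimates are generous and it would be very large. We do not settle the dimensions $4\leq n<n_0$. Euclidean balls of radius $1-\delta$ show that the exponent $n\delta$ has the optimal order.
\end{remark}

Yan-Zhu \cite{YZ26} proved that a complete manifold with $\Ric\geq0$ and $\Pi\geq1$ is compact. We may therefore apply Theorem \ref{thm.main} to the universal cover.

\begin{corollary}
Let $(M^n,g)$, $n\geq n_0$, be complete with $\Ric\geq0$ and $\Pi\geq1$. Then $|\pi_1(M)|\,|\partial M|\leq|\mathbb{S}^{n-1}|$.
\end{corollary}

Our approach replaces the Laplacian of $\partial M$ by an operator on $M$. Let $V$ solve $\Delta V=n$ with $V|_{\partial M}=0$, and put $L=(1+2V)\Delta$. On the ball, $L$ is the sum of the spherical Laplacian and a radial operator. We start the Neumann heat flow of $L$ from a measure spread along an entire gradient line of $V$. On the ball this produces exactly the heat kernel of $\mathbb{S}^{n-1}$. We then randomize the time by the law of Hartman-Watson \cite{HW74}, which turns the spherical heat kernel into a multiple of $e^{\kappa x\cdot y}$. The logarithm of this function is linear on the cone over the sphere, so the Bochner formula on the cone loses nothing in the model case.

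On a general manifold, the resulting entropy identity bounds $\log(n|M|/|\mathbb{S}^{n-1}|)$ by an integral of Bochner terms. These contain a gain of order $n\eps$, where $\eps\geq\delta$ measures how far $V$ is from the model. They also contain errors due to the direction $\nabla V$. After averaging over all gradient lines, the errors are $O(\eps\log^3n)$. Both quantities are linear in $\eps$, and this is why we get an exact inequality for large $n$.

Several ingredients come from earlier work. The P-function in Lemma \ref{lem.P} is Weinberger's \cite{Wei71}. Trading boundary convexity for interior curvature by a conformal change is a device of F.-Y. Wang \cite{WanF14}. The Fisher metric of the heat kernel was recently used to control entropy and volume growth by Ge \cite{Ge26}; see also Chow-Koirala \cite{CK26}.

Section \ref{sec2} introduces $L$ and the gradient lines. In Section \ref{sec3} we show that the heat flow stays almost constant along these lines. Section \ref{sec4} contains the entropy formula. In Section \ref{sec5} we estimate its Bochner term and prove Theorem \ref{thm.main}.

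\section{The torsion function and a conformal change}\label{sec2}
Throughout, $M$ is compact with $\Ric\geq0$ and $\Pi\geq1$. We write $\Sigma=\partial M$ and $m=n-1$, and we denote by $\nu$, $H$ and $\sigma$ the outer normal, mean curvature and area measure of $\Sigma$. The letters $c,C$ stand for positive absolute constants, while $C_M$ may depend on $(M,g)$. The dimension is assumed to exceed an absolute constant, which is increased finitely many times.

We use two known results. The first is Escobar's bound $\sigma_1>\frac12$ \cite{Esc97}. If $\bar\zeta$ is the mean of $\zeta$ over $\Sigma$, it gives
\begin{align}\label{eq.Steklov}
\int_\Sigma(\zeta-\bar\zeta)^2\dd\sigma\leq2\int_M|\nabla\zeta|_g^2\dd v_g.
\end{align}
The second concerns the Neumann semigroup $P_t=e^{tL}$ of a weighted Laplacian $L$ on a compact manifold with convex boundary and nonnegative Bakry-\'Emery tensor $\Ric_L$ (see \cite[Section 5.5]{BGL14} and \cite[Chapter 3]{WanF14}):
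\begin{gather}
|\nabla P_t\zeta|^2\leq P_t|\nabla\zeta|^2,\qquad
P_t(\zeta^2\log\zeta^2)-P_t\zeta^2\log P_t\zeta^2\leq4tP_t|\nabla\zeta|^2,\label{eq.LSI}\\
2t|\nabla P_t\zeta|^2\leq P_t\zeta^2,\qquad
t|\nabla P_t\zeta|^2\leq P_t\zeta\,\big(P_t(\zeta\log\zeta)-P_t\zeta\log P_t\zeta\big).\label{eq.reverse}
\end{gather}
In the last inequality $\zeta\geq0$.

Let $\Delta V=n$, $V|_\Sigma=0$ and $\chi:=\frac{\partial V}{\partial\nu}$. Then $V\leq0$, $\chi>0$ and
\begin{align}\label{eq.chi}
\int_\Sigma\chi=n|M|,\qquad\int_\Sigma(1-\chi)=\delta|\Sigma|,\qquad\int_\Sigma\chi(1-\chi)\leq\delta n|M|,
\end{align}
where the inequality follows from Cauchy-Schwarz.

\begin{lemma}\label{lem.P}
We have $|\nabla V|^2\leq1+2V$. In particular $\chi\leq1$ and $\delta\geq0$. If $\delta=0$, then $M$ is isometric to $\mathbb{B}^n$. If $\delta>0$, then $1+2V>0$ on $M$.
\end{lemma}
\begin{proof}
The function $P=|\nabla V|^2-2V$ is subharmonic by the Bochner formula. At a maximum point on $\Sigma$,
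\[0\leq\partial_\nu P=2\chi(m-H\chi)\leq2m\chi(1-\chi).\]
Hence $P\leq1$. If $\delta>0$, then $P\not\equiv1$, so $P<1$ in the interior and $1+2V>0$. If $\delta=0$, then $H\equiv m$ and equality holds in Ros' inequality $\int_\Sigma H^{-1}\geq\frac nm|M|$. This characterizes Euclidean balls \cite{Ros87}.
\end{proof}

Next we dispose of very thin manifolds.

\begin{lemma}\label{lem.thin}
If $|\Sigma|\geq e^{-n}|\mathbb{S}^m|$, then $|\Sigma|\leq Cn^2|M|$.
\end{lemma}
\begin{proof}
Let $h_x$ be the Neumann heat kernel of $\Delta$ with pole $x$ at time $t=n|M|/|\Sigma|$. By \eqref{eq.reverse}, $\int_M|\nabla_x\sqrt{h_x}|^2\leq n/(8t)$. Apply \eqref{eq.Steklov} to $x\mapsto\sqrt{h_x(z)}$ and integrate in $z$. It follows that the mean of $\|\sqrt{h_x}-\sqrt{h_{x'}}\|_2^2$ over $\Sigma\times\Sigma$ is at most $\frac12$. So for some $x$, the points $x'\in\Sigma$ with $\int\sqrt{h_xh_{x'}}\geq\frac12$ make up at least half of the area. Laplacian comparison and convexity give $\int d(x,\cdot)^2h_x\leq2nt$. For such $x'$ we get
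\[\tfrac12d(x,x')\leq\int\big(d(x,\cdot)+d(x',\cdot)\big)\sqrt{h_xh_{x'}}\leq2\sqrt{2nt}.\]
Let $\rho>0$ be the infimum of the radii of balls containing at least half of the area of $\Sigma$. We have shown that $\rho^2\leq32n^2|M|/|\Sigma|$.

By Bishop-Gromov, a ball of radius $2\rho$ is covered by $C^n$ balls of radius $\rho/4$. Hence some ball of radius $\rho/4$ contains area at least $C^{-n}|\Sigma|$. Let $\zeta$ be a $(4/\rho)$-Lipschitz cutoff, equal to $1$ on this ball and vanishing off the concentric ball of radius $\rho/2$. The latter ball contains less than half of the area, so $\int_\Sigma\zeta^2\leq2\int_\Sigma(\zeta-\bar\zeta)^2$. Now \eqref{eq.Steklov} and Bishop's inequality give $C^{-n}|\Sigma|\leq64\rho^{n-2}|\mathbb{B}^n|$. Thus $\rho\geq c$, and the lemma follows.
\end{proof}

By these two lemmas, it suffices to prove Theorem \ref{thm.main} under the following assumption, which is in force from now on:
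\begin{align}\label{eq.standing}
\delta>0,\qquad1-\delta\geq\frac1{Cn}.
\end{align}
Define
\[r=\sqrt{1+2V}\in(0,1],\quad\phi=\log r,\quad\hat g=r^{-2}g,\quad L=r^2\Delta_g,\quad\dd\mu=Z^{-1}r^{-2}\dd v_g,\]
where $Z\geq|M|$ is chosen so that $\mu(M)=1$. \emph{From here on, gradients, Hessians, norms and dot products refer to $\hat g$ unless they carry the subscript $g$, and $\dv$ is the divergence with respect to $\mu$.} Note that $\hat g=g$ along $\Sigma$. Set
\[\xi=\nabla\phi=\nabla_gV,\qquad\beta=|\xi|^2=r^{-2}|\nabla V|_g^2\leq1,\qquad B=\nabla^2\phi.\]
Then $L=\Delta_{\hat g}+(n-2)\xi=\dv\nabla$, $\nabla\beta=2B\xi$, and $\xi=\chi\nu$ on $\Sigma$. The formulas for a conformal change give
\begin{align}\label{eq.curv}
L\phi=n-2\beta,\qquad\Ric_L=\Ric_g+(n-2\beta)\hat g-(n-2)\dd\phi\otimes\dd\phi,\qquad\hat\Pi=\Pi-\chi g.
\end{align}
Thus $\Ric_L\geq0$ and $\hat\Pi\geq1-\chi\geq0$, so \eqref{eq.LSI} and \eqref{eq.reverse} hold for $P_t=e^{tL}$. We measure the deviation from the model by
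\[b=\int(1-\beta)\dd\mu,\qquad\eps=\delta+\frac bn.\]
Integrating $L\phi=n-2\beta$, we find
\begin{align}\label{eq.Z}
(n-2+2b)Z=n|M|.
\end{align}

Flow a point $y\in\Sigma$ along $-\xi$ for time $\tau\geq0$. This embeds $\Sigma\times[0,\infty)$ in $M$, and $\Delta_gV=n$ gives $\dd v_g=e^{-n\tau}\chi(y)\dd\tau\dd\sigma(y)$. By \eqref{eq.chi} the image has full measure. Let $\pi(y,\tau)=y$ and $\eta=\pi_*\mu$, and write $\mu=\int\mu_y\dd\eta(y)$, where $\mu_y$ is a probability measure on the line $\pi^{-1}(y)$. Since $\partial_\tau\phi=-\beta$, we have $r\geq e^{-\tau}$, and hence
\begin{align}\label{eq.eta}
\frac{\dd\eta}{\dd\sigma}\leq\frac{\chi}{(n-2)Z}.
\end{align}
The density of $\mu_y$ in the variable $\tau$ has logarithmic derivative $-(n-2\beta)\leq-(n-2)$. Integration by parts along the line therefore gives Hardy's inequality
\begin{align}\label{eq.Hardy}
\int(\zeta-\zeta(y))^2\dd\mu_y\leq\frac4{(n-2)^2}\int(\xi\zeta)^2\dd\mu_y.
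\end{align}
It also gives $\int(\tau+\phi)(n-2\beta)\dd\mu_y=\int(1-\beta)\dd\mu_y$. As $\tau+\phi\geq0$, we obtain
\begin{align}\label{eq.tau}
\int(\tau+\phi)\dd\mu\leq\frac b{n-2}.
\end{align}

\begin{lemma}\label{lem.B}
We have
\begin{align}\label{eq.beta}
L\beta\geq|B|^2-16\ \text{ in }M,\qquad\partial_\nu\beta\leq2(n+1)\chi(1-\chi)\ \text{ on }\Sigma.
\end{align}
Moreover,
\[\|B\|^2:=\int|B|^2\dd\mu\leq Cn^2\eps,\qquad\int(1-\beta)^2\dd\mu\leq\int(\log\beta)^2\dd\mu\leq C\eps\log^2n.\]
\end{lemma}
\begin{proof}
The Bochner formula for $\phi$ and \eqref{eq.curv} give $L\beta\geq2|B|^2-4\xi\beta$, and $|\xi\beta|\leq2|B|$. On $\Sigma$ we have $\partial_\nu\beta=2\chi(n-H\chi-\chi^2)$. This proves \eqref{eq.beta}. By the divergence theorem,
\[\int\xi\beta\dd\mu\leq\int(1-\beta)(n-2\beta)\dd\mu\leq nb.\]
Integrating the Bochner inequality and using \eqref{eq.chi}, we get $\|B\|^2\leq n(n+1)\delta+2nb$.

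On each line $\beta>0$, $|\xi\log\beta|\leq2|B|$ and $\beta(y)=\chi(y)^2$. So \eqref{eq.Hardy} and \eqref{eq.eta} yield
\[\int(\log\beta)^2\dd\mu\leq C\eps+C\,\frac{\int_\Sigma\chi\log^2\chi}{\int_\Sigma\chi}.\]
If $\delta\leq\frac12$, the quotient is at most $C\delta$, because $\chi\log^2\chi\leq C(1-\chi)$. If $\delta>\frac12$, it is at most $C\log^2n$, by $\chi\log^2\chi\leq(\chi+\frac1n)\log^2n$ and \eqref{eq.standing}.
\end{proof}

\section{The heat flow from a gradient line}\label{sec3}
Let $h_t$ be the kernel of $P_t$ with respect to $\mu$, and put
\[p_t(x,y)=\int h_t(x,x')\dd\mu_y(x'),\qquad x\in M,\ y\in\Sigma.\]
For $t>0$ this kernel is positive and smooth in $x$, with bounds uniform in $y$. It has integral one in each variable, with respect to $\mu$ and $\eta$. For any such kernel $p$ we write
\[u=\log p,\qquad w=\xi u,\qquad\av{\psi}(x)=\int_\Sigma\psi\,p\dd\eta(y),\qquad\E\psi=\int_M\av\psi\dd\mu.\]
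The Fisher metric is $F=\av{\dd u\otimes\dd u}$, and $f=\tr F$. The Neumann condition gives $w=0$ for $x\in\Sigma$.

For a function $\psi$ of $y$ alone, $\av\psi=P_t(\psi\circ\pi)$. Hence \eqref{eq.reverse} shows that, for every unit vector $e\in T_xM$ and $\lambda>0$,
\begin{align}\label{eq.Fisher}
F\leq\frac{\hat g}{2t},\qquad\av{\mathbf 1_{\{\partial_eu\geq\lambda\}}}\leq\exp(-\lambda^2t).
\end{align}
For the first bound take $\psi=\partial_eu(x,\cdot)$, and for the second take the indicator function itself.

On the ball $w\equiv0$. In general we have the following estimate.

\begin{proposition}\label{prop.W}
For the kernel $p_t$, the function $W(t)=\E w^2$ satisfies
\[\sup_{t>0}W(t)\leq Cn^2\eps,\qquad\int_0^\infty W(t)\dd t\leq C\eps\log n.\]
\end{proposition}
\begin{proof}
Unmarked integrals in this proof are over $M$ with respect to $\mu$, with $y$ fixed. The Bochner formula and the identity $\dv B=\nabla L\phi+\Ric_L(\xi)$ give
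\[L(\xi p)=\xi Lp+2\dv(B\nabla p)-\nabla L\phi\cdot\nabla p.\]
Since $\nabla L\phi=-4B\xi$, the function $\xi p=pw$ solves
\begin{align}\label{eq.comm}
(\partial_t-L)(pw)=-2\dv(B\nabla p)-4B(\xi,\nabla p),\qquad pw|_\Sigma=0.
\end{align}
Let $\Psi$ be $C^{1,1}$ with $\Psi(0)=\Psi'(0)=0$, and let $\psi\in C^\infty(M)$. Then \eqref{eq.comm} implies
\begin{align}\label{eq.energy}
\frac{\dd}{\dd t}\E\big[\psi\Psi(w)\big]=\E\Big[\Psi L\psi-\psi\Psi''|\nabla w|^2+2B\big(\nabla u,\nabla(\psi\Psi')-2\psi\Psi'\xi\big)\Big].
\end{align}
There is no boundary term, since $\Psi(w)$ and $\Psi'(w)$ vanish on $\Sigma$.

\textbf{Step 1:} We show that $W(t)\leq C\|B\|^2$ for $t\leq1$. Fix $y$ and $t$. Let $\zeta_s$, $0\leq s\leq t$, solve $\partial_s\zeta+L\zeta=0$ with Dirichlet condition, where $\zeta_t$ is smooth with compact support in the interior. As $s\to0$,
\[\int p_sw_s\zeta_s=-\int p_s\dv(\zeta_s\xi)\longrightarrow-\int\dv(\zeta_0\xi)\dd\mu_y=0.\]
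The last equality is integration by parts along the line, using $\zeta_0(y)=0$. Thus
\begin{align}\label{eq.Duhamel}
\int p_tw_t\zeta_t=2\int_0^t\Big(\int p_sB(\nabla u_s,\nabla\zeta_s-2\zeta_s\xi)\Big)\dd s.
\end{align}
The function $N(s)=\int p_s\zeta_s^2$ has derivative $N'=2\int p_s|\nabla\zeta_s|^2$. This derivative is nondecreasing by the Bochner formula, because $\Ric_L\geq0$ and $\partial_\nu|\nabla\zeta|^2=2(\chi-H)(\partial_\nu\zeta)^2\leq0$ on $\Sigma$. Hence $N(s)\leq N(t)$ and $N'(s)\leq N(t)/(t-s)$. Take the supremum in \eqref{eq.Duhamel} over $N(t)=1$, and then the $L^2(\eta)$ norm in $y$. Minkowski's inequality and \eqref{eq.Fisher} give
\[W(t)^{1/2}\leq C\int_0^t\frac{(\E|B\nabla u_s|^2)^{1/2}}{\sqrt{t-s}}\dd s\leq C\|B\|\int_0^t\frac{\dd s}{\sqrt{s(t-s)}}\leq C\|B\|.\]

\textbf{Step 2:} Put $\gamma=n/4$ and $t_0=C_0/n^2$, where $C_0$ is a large absolute constant. We may assume $t_0\leq1/n$. We claim that for all $y$, all $t\geq t_0$ and all Lipschitz $v\geq0$,
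\begin{align}\label{eq.Nash}
\int p_tv^2\leq\frac t6\int p_t\Big(|\nabla v|^2+\frac{n^2}8r^\gamma v^2\Big).
\end{align}
Note that $Lr^k=kr^k(n+(k-2)\beta)$. The function $\psi_1=r^{-\gamma}+\gamma\phi$ satisfies
\[\partial_\nu\psi_1=0,\qquad\tfrac12r^{-\gamma}\leq\psi_1\leq r^{-\gamma},\qquad L\psi_1\leq\tfrac{\gamma n}2(2-\psi_1).\]
Also $\int r^{-\gamma}\dd\mu_y\leq n/(n-2-\gamma)\leq2$. Therefore $\int p_tr^{-\gamma}\leq4$ for all $t$, and so $(\int p_tv)^2\leq4\int p_tr^\gamma v^2$.

By Jensen's inequality, the entropy of $v^2$ in \eqref{eq.LSI} is at least $P_tv^2\log\big(P_tv^2/(P_tv)^2\big)$. Distinguishing whether this logarithm exceeds $48$, we get
\[P_tv^2\leq\frac t{12}P_t|\nabla v|^2+e^{48}(P_tv)^2.\]
Integrate this against $\mu_y$. By \eqref{eq.Hardy} and \eqref{eq.LSI}, the variance of $P_tv$ under $\mu_y$ is at most $Cn^{-2}\int p_t|\nabla v|^2$, and its mean is $\int p_tv$. This proves \eqref{eq.Nash}.

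\textbf{Step 3:} We control the very negative values of $w$. Let
\[v=\max\{-w-n/4,\,0\},\qquad\psi=2-r^\gamma,\qquad Y=\E[\psi v^2].\]
Then $1\leq\psi\leq2$, $|\nabla\psi|\leq nr^\gamma$ and $L\psi\leq-\frac{n^2}4r^\gamma$. By \eqref{eq.energy} and Young's inequality,
\begin{align*}
Y'&\leq-\E\Big[2|\nabla v|^2+\frac{n^2}4r^\gamma v^2\Big]+C\,\E\big[|B\nabla u|(|\nabla v|+nr^\gamma v+v)\big]\\
&\leq-\E\Big[|\nabla v|^2+\frac{n^2}8r^\gamma v^2\Big]+\frac Yt+C(1+t)\,\E\big[|B\nabla u|^2\mathbf 1_{\{v>0\}}\big].
\end{align*}
At each $x$, \eqref{eq.Fisher} gives $\av{(\partial_eu)^4}\leq Ct^{-2}$ and $\av{\mathbf 1_{\{v>0\}}}\leq\exp(-n^2t/16)$. Diagonalize $B(x)$ and apply Cauchy-Schwarz to the last term. Together with \eqref{eq.Nash}, this yields
\[Y'\leq-\frac{2Y}t+C\,\frac{1+t}t\exp(-n^2t/32)\|B\|^2,\qquad t\geq t_0.\]
Since $Y(t_0)\leq2W(t_0)\leq C\|B\|^2$, integrating $(t^2Y)'$ gives
\begin{align}\label{eq.Y}
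Y(t)\leq C\|B\|^2(n^2t)^{-2},\qquad t\geq t_0.
\end{align}

\textbf{Step 4:} Let $v_0=|w|$ where $w\geq-n/4$, and $v_0=(w+n/2)_+$ elsewhere. Then $|w|\leq v_0+2v$ and $|\nabla v_0|\leq|\nabla w|$. The identity $\int\dv(pv_0^2\xi)=0$ reads
\[\E\big[v_0^2(n-2\beta+w)\big]=-2\,\E[v_0\,\xi v_0].\]
Where $v_0\neq0$ we have $n-2\beta+w\geq n/3$. Hence $\E v_0^2\leq36n^{-2}\E|\nabla w|^2$, and
\[W\leq72n^{-2}\,\E|\nabla w|^2+8Y.\]
Now \eqref{eq.energy} with $\Psi=w^2$ and $\psi=1$ gives
\begin{align}\label{eq.Wode}
W'\leq-\E|\nabla w|^2+W+C\,\E|B\nabla u|^2\leq-cn^2W+Cn^2Y+C\,\E|B\nabla u|^2.
\end{align}
For $t\geq t_0$ the last two terms are at most $Cn^2\|B\|^2$, by \eqref{eq.Y} and \eqref{eq.Fisher}. So $W\leq C\|B\|^2$ for all $t$. By Lemma \ref{lem.B}, this is the first assertion.

\textbf{Step 5:} To integrate \eqref{eq.Wode} up to $t=\infty$, we need more decay than $F\leq\hat g/(2t)$ provides. Let $\theta\in(0,1)$ be an absolute constant, to be fixed below. By the Bochner formula, \eqref{eq.curv} and $f\geq\av{w^2}$,
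\[(\partial_t-L)f\leq-2\av{\Ric_L(\nabla u,\nabla u)}\leq-\theta n\big(f-\av{w^2}\big),\qquad\partial_\nu f\leq-2(1-\chi)f.\]
For $t\geq1/n$ put $k=(f-n^2e^{-\theta(nt-1)})_+$. By \eqref{eq.Fisher}, $k=0$ at $t=1/n$. In the weak sense,
\[(\partial_t-L)k\leq\theta n(\av{w^2}-k),\qquad\partial_\nu k\leq-2(1-\chi)k.\]
Test this with $n+2-\beta$ and use \eqref{eq.beta}. The boundary integrand is at most $k\big(\partial_\nu\beta-2(n+1)(1-\chi)\big)\leq0$. If $\theta n^2\geq16$, we obtain
\[\frac{\dd}{\dd t}\int(n+2-\beta)k\leq-\int|B|^2k+2\theta n^2W.\]
Hence $\int_{1/n}^T(\int|B|^2k)\dd t\leq2\theta n^2\int_{1/n}^TW\dd t$. We bound $\E|B\nabla u|^2$ by $\|B\|^2/(2t)$ for $t\leq1$, and by $n^2e^{-\theta(nt-1)}\|B\|^2+\int|B|^2k$ for $t\geq1$. For $n$ large in terms of $\theta$, this gives
\[\int_{t_0}^T\E|B\nabla u|^2\dd t\leq2\|B\|^2\log n+2\theta n^2\int_{t_0}^TW\dd t.\]
Integrate \eqref{eq.Wode} over $[t_0,T]$, use \eqref{eq.Y}, and fix $\theta$ so small that the last term is absorbed. We get $n^2\int_{t_0}^TW\dd t\leq C\|B\|^2\log n$ for every $T$. Step 1 covers $[0,t_0]$, and Lemma \ref{lem.B} completes the proof.
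\end{proof}

\section{An entropy formula on the cone}\label{sec4}
Let $I_\ell,K_\ell$ be the modified Bessel functions of a variable $\kappa>0$. Put
\[\alpha=\frac{n-2}2,\qquad D=\kappa\partial_\kappa,\qquad\Phi(\kappa)=\frac1{|\mathbb{S}^m|}\int_{\mathbb{S}^m}e^{\kappa x_1}=\Gamma(\alpha+1)\Big(\frac2\kappa\Big)^\alpha I_\alpha,\]
and
\[a=D\log\Phi=\frac{\kappa I_{\alpha+1}}{I_\alpha},\qquad\omega=\frac{I_\alpha K_{\alpha-1}}{2\kappa}.\]
Bessel's equation gives
\begin{align}\label{eq.Riccati}
Da-a=\kappa^2-a^2-ma.
\end{align}
The left side equals $\kappa^2(\log\Phi)''\geq0$. So $a$ is increasing and $a\leq\min\{\kappa,\kappa^2/m\}$. The recurrence $2\ell I_\ell=\kappa(I_{\ell-1}-I_{\ell+1})$ gives $a\geq\kappa^2/(n+\kappa)$.

Hartman and Watson \cite{HW74} proved that $I_\ell(\kappa)$ is a completely monotone function of $\ell^2$. Hence there are probability measures $\Theta_\kappa$ on $(0,\infty)$ with
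\begin{align}\label{eq.HW}
\int e^{-\lambda t}\dd\Theta_\kappa(t)=\frac{I_{\sqrt{\alpha^2+\lambda}}(\kappa)}{I_\alpha(\kappa)},\qquad\lambda\geq0.
\end{align}

\begin{lemma}\label{lem.Bessel}
The functions $(n+\kappa)^2\omega$ and $(n+\kappa)I_\alpha K_\alpha$ lie between two positive absolute constants. Moreover,
\[\int_0^\infty a\omega\dk=\frac1{4(n-2)},\qquad\int\frac{\dd\Theta_\kappa(t)}t\leq n+3\kappa,\]
and $\int_0^\infty I_\alpha K_\alpha\,\Theta_\kappa\dk$ is Lebesgue measure on $(0,\infty)$.
\end{lemma}
\begin{proof}
The Wronskian identity $I_\alpha K_{\alpha-1}+I_{\alpha-1}K_\alpha=1/\kappa$ gives
\[\frac1{2\omega}=\kappa^2+\frac{\kappa I_{\alpha-1}}{I_\alpha}\cdot\frac{\kappa K_\alpha}{K_{\alpha-1}},\qquad\frac1{I_\alpha K_\alpha}=\frac{\kappa I_{\alpha-1}}{I_\alpha}+\frac{\kappa K_{\alpha-1}}{K_\alpha}.\]
By the recurrences and monotonicity in the order, both factors in the first formula lie between $\max\{\kappa,n-4\}$ and $n+\kappa$. This proves the first statement.

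For $\ell>\ell'\geq0$ we have $D(K_{\ell'}DI_\ell-I_\ell DK_{\ell'})=(\ell^2-\ell'^2)I_\ell K_{\ell'}$, and so $\int_0^\infty I_\ell K_{\ell'}\dk=(\ell^2-\ell'^2)^{-1}$. The choice $(\ell,\ell')=(\alpha+1,\alpha-1)$ evaluates $\int a\omega\dk$. The choice $(\sqrt{\alpha^2+\lambda},\alpha)$ shows that the last measure has Laplace transform $1/\lambda$. Finally, integrating \eqref{eq.HW} in $\lambda$,
\[\int\frac{\dd\Theta_\kappa}t=\int_\alpha^\infty\frac{2\ell I_\ell}{I_\alpha}\dd\ell\leq\sum_{j\geq0}(2\alpha+2j+1)\frac{I_{\alpha+j}}{I_\alpha}\leq n+3\kappa,\]
because $\sum_{j\geq1}2(\alpha+j)I_{\alpha+j}=\kappa(I_\alpha+I_{\alpha+1})$.
\end{proof}

\emph{For the rest of the paper, the symbols $u,w,F,f,\av\cdot,\E$ refer to the kernel}
\[p(\kappa,x,y)=\int p_t(x,y)\dd\Theta_\kappa(t).\]
The spectral multiplier \eqref{eq.HW} and its $\kappa$-derivatives decay faster than any power of $\lambda$. So $p$ is smooth in $(\kappa,x)$, with local bounds uniform in $y$, and it satisfies the Neumann condition. By Bessel's equation,
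\begin{align}\label{eq.cone}
\big(D^2+(n-2)D+L\big)(\Phi p)=\kappa^2\Phi p.
\end{align}
Equivalently, $\cA p+Lp=0$, where
\[\cA=D^2+(n-2+2a)D=I_\alpha^{-2}D\,I_\alpha^2D.\]
The Fisher metric is convex in the kernel. Hence \eqref{eq.Fisher}, Proposition \ref{prop.W} and Lemma \ref{lem.Bessel} give
\begin{align}\label{eq.transfer}
F\leq C(n+\kappa)\hat g,\qquad\E w^2\leq Cn^2\eps,\qquad\int_0^\infty\omega\,(n+\kappa)\,\E w^2\dk\leq C\eps\log n.
\end{align}

We study the entropy $S(\kappa)=\E u\geq0$. On the ball, $p=e^{\kappa\,\pi(x)\cdot y}/\Phi$ and the entropy is $S_0=a-\log\Phi$. By \eqref{eq.Riccati}, $\cA S_0=\kappa^2-a^2$. By Laplace's method,
\begin{align}\label{eq.S0}
S_0=\log|\mathbb{S}^m|+\frac m2\log\frac\kappa{2\pi e}+o(1)\qquad\text{as }\kappa\to\infty.
\end{align}
Set
\[s=Du,\qquad A=a+s,\qquad X=A^2+|\nabla u|^2.\]
Then \eqref{eq.cone} becomes
\begin{align}\label{eq.log}
DA+(n-2)A+Lu+X=\kappa^2.
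\end{align}
The Bochner term of $\log(\Phi p)$ on the cone, and its integral, are
\begin{align*}
\Lambda&=(DA-A)^2+2|\nabla A-\nabla u|^2+|\nabla^2u|^2+2ALu+mA^2\\
&\qquad+\Ric_L(\nabla u,\nabla u)-(n-2)|\nabla u|^2,\\
G(\kappa)&=\E\Lambda+Z^{-1}\int_\Sigma\av{\hat\Pi(\nabla u,\nabla u)}\dd\sigma.
\end{align*}

\begin{lemma}\label{lem.upper}
Suppose $G\geq G_-$, where $G_-$ is locally bounded and $\int_0^\infty\omega|G_-|\dk<\infty$. Then
\[\limsup_{\kappa\to\infty}\,(S-S_0)\leq-2\int_0^\infty\omega G_-\dk.\]
\end{lemma}
\begin{proof}
The Bochner formula and \eqref{eq.log} give
\[\big(D^2+(n-2)D+L-\kappa^2\big)\big[\Phi p\,(\kappa^{-2}X-1)\big]=2\kappa^{-2}\Phi p\,\Lambda.\]
On $\Sigma$ we have $\partial_\nu X=-2\hat\Pi(\nabla u,\nabla u)$. Integrate in $x$ and $y$, and put $R=\kappa^{-2}\E X-1$. Since also $\cA S=\E(s^2+|\nabla u|^2)$ and $\E s=0$, we obtain the system
\begin{align}\label{eq.system}
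\cA(S-S_0)=\kappa^2R,\qquad\cA R=2\kappa^{-2}G.
\end{align}

We next record the behavior of $S$ at the two ends. The entropy of $p_t$ decays exponentially as $t\to\infty$, and its derivative is at least $-n/(2t)$. So it is at most $C_Mt^{-1/2}$. By convexity, $S\leq C_M(\int t^{-1}\dd\Theta_\kappa)^{1/2}$. Hence $S=O(\sqrt\kappa)$ at infinity. Also $S\to0$ as $\kappa\to0$, because $I_\ell\leq(\kappa/2)^{\ell-\alpha}I_\alpha$ for $\ell\geq\alpha$.

The variable $z=K_\alpha/I_\alpha$ decreases from $\infty$ to $0$, and $\cA=I_\alpha^{-4}\partial_z^2$. The operator
\[\mathcal G\psi(\kappa)=\int_0^\infty z(\max\{\kappa,\kappa'\})\,\psi(\kappa')I_\alpha(\kappa')^2\frac{\dd\kappa'}{\kappa'}\]
satisfies $\cA\mathcal G\psi=-\psi$. We have $\mathcal G(\kappa^2z)=\kappa K_{\alpha-1}/(2I_\alpha)$. Indeed, $\cA$ maps both sides to $-\kappa^2z$, since $\kappa K_{\alpha-1}=-DK_\alpha-\alpha K_\alpha$. Both sides vanish at $\kappa=\infty$ and are $o(z)$ at $\kappa=0$. Define
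\[R_1=-2\mathcal G(\kappa^{-2}G_-),\qquad S_1(\kappa)=\int_0^\kappa\big(z(\kappa')-z(\kappa)\big)\kappa'^2R_1(\kappa')I_\alpha(\kappa')^2\frac{\dd\kappa'}{\kappa'}.\]
By Fubini's theorem these integrals converge absolutely, and
\[\cA S_1=\kappa^2R_1,\qquad S_1(0+)=0,\qquad S_1(\infty)=-2\int_0^\infty\omega G_-\dk.\]
Let $\tilde R=R-R_1$ and $\tilde S=S-S_0-S_1$. By \eqref{eq.system}, $\tilde R$ is convex in $z$ and $\cA\tilde S=\kappa^2\tilde R$.

Suppose $\tilde R>0$ somewhere. By convexity there is $c_1>0$ such that either $\tilde R\geq c_1$ for all large $\kappa$, or $\tilde R\geq c_1z$ for all small $\kappa$. In the first case $\tilde S$ grows at least linearly in $\kappa$. In the second case $D(I_\alpha^2D\tilde S)\geq c_2\kappa^2$ near $0$. Then $|D\tilde S|\geq c_3\kappa^{2-2\alpha}$ for small $\kappa$, with $c_2,c_3>0$, and $\tilde S$ is unbounded near $0$. Both cases contradict the behavior of $S$.

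Thus $\tilde R\leq0$. So $\tilde S$ is concave in $z\in(0,\infty)$ and tends to $0$ as $z\to\infty$. It follows that $\tilde S\leq0$.
\end{proof}

The volume of $M$ appears in the limit $\kappa\to\infty$.

\begin{lemma}\label{lem.lower}
We have
\[\liminf_{\kappa\to\infty}\,(S-S_0)\geq\log\frac{n|M|}{|\mathbb{S}^m|}-\Big(\frac12+\frac4{n-2}\Big)b.\]
\end{lemma}
\begin{proof}
Let $J=\det(\dd\pi\dd\pi^*)^{1/2}$ be the normal Jacobian of $\pi$ with respect to $\hat g$. The coarea formula and $\dd v_g=e^{-n\tau}\chi\dd\tau\dd\sigma$ give
\[J=e^{n(\tau+\phi)}\sqrt\beta/(\chi\circ\pi).\]
Note that $|\log J|\leq C_M(1+\tau)$. We claim that, with $M$ fixed and $\kappa\to\infty$,
\begin{align}\label{eq.short}
S\geq\frac m2\log\frac\kappa{2\pi e}-\int\log\frac{\dd\eta}{\dd\sigma}\dd\eta-\int\log J\dd\mu-o(1).
\end{align}
By \eqref{eq.eta}, \eqref{eq.tau} and $-\log\beta\geq1-\beta$, the two integral terms add up to at least
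\[\log\big((n-2)Z\big)-\frac{nb}{n-2}+\frac b2.\]
By \eqref{eq.Z}, $\log((n-2)Z)\geq\log(n|M|)-\frac{2b}{n-2}$. So the lemma follows from \eqref{eq.short} and \eqref{eq.S0}.

To prove \eqref{eq.short}, let $x_t$ be the reflecting $L$-diffusion from $x$, and let $T$ be an independent time with law $\Theta_\kappa$. Write $\mathbf E_x$ for the expectation. The point $\pi(x_T)$ has law $p(\kappa,x,\cdot)\eta$. For any positive functions $k_x$ with $\int_\Sigma k_x\dd\sigma\leq1$, Jensen's inequality gives
\begin{align}\label{eq.Gibbs}
S\geq-\int\log\frac{\dd\eta}{\dd\sigma}\dd\eta+\int\mathbf E_x\log k_x(\pi(x_T))\dd\mu(x).
\end{align}
Fix a small $\vartheta>0$ depending on $M$. Call $x$ good if $\tau(x)\leq\vartheta\log\kappa$ and its distance from $\Sigma$ exceeds $\kappa^{-1/3}$. The remaining points have measure $o(1/\log\kappa)$, and for them we take $k_x=1/|\Sigma|$.

For good $x$, use the coordinates $\upsilon=(\dd\pi_x\dd\pi_x^*)^{-1/2}\exp_{\pi(x)}^{-1}$ on a normal ball of fixed radius in $\Sigma$. Extend $\xi$ slightly beyond $\Sigma$. The first two derivatives of its time-$\tau$ flow, and of the inverse flow, are at most $C_Me^{C_M\tau}$. So if $\vartheta$ is small and $\kappa$ is large, $\Upsilon=\upsilon\circ\pi$ is smooth on the ball $U$ of radius $\kappa^{-1/3}$ about $x$, with
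\[\Upsilon(x)=0,\qquad|\dd\Upsilon(x)|^2=m,\qquad|\nabla^2\Upsilon|\leq\kappa^{1/20}.\]
Hence $L|\Upsilon|^2\leq2m+o(1)$ on $U$, uniformly in good $x$.

By \eqref{eq.HW} and the expansion of $I_\ell$ at infinity, the mean of $1-e^{-T}$ is $(1+o(1))/(2\kappa)$. Thus $T>\kappa^{-3/4}$ with probability $O(\kappa^{-1/4})$, and the mean of $\min\{T,\kappa^{-3/4}\}$ is at most $(1+o(1))/(2\kappa)$. Let $\Omega$ be the event that $T\leq\kappa^{-3/4}$ and the path stays in $U$ up to time $T$. Apply It\^o's formula to the squared distance from $x$ and to $|\Upsilon|^2$, stopping at the exit from $U$. We find that $\Omega$ has probability $1-O(\kappa^{-1/12})$, and that
\[\mathbf E_x\big[|\Upsilon(x_T)|^2\mathbf 1_\Omega\big]\leq\frac{m+o(1)}\kappa.\]
Choose
\[k_x\dd\sigma=\Big(1-\frac1\kappa\Big)\Big(\frac\kappa{2\pi}\Big)^{m/2}e^{-\kappa|\upsilon|^2/2}\dd\upsilon+\frac{\dd\sigma}{\kappa|\Sigma|},\]
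with the first term restricted to the coordinate ball. On $\Omega$,
\[\log k_x(\pi(x_T))\geq\frac m2\log\frac\kappa{2\pi}-\log J(x)-\frac\kappa2|\Upsilon(x_T)|^2-o(1).\]
Off $\Omega$ the left side is at least $-C_M\log\kappa$. Substituting in \eqref{eq.Gibbs} gives \eqref{eq.short}.
\end{proof}

\section{The proof of Theorem \ref{thm.main}}\label{sec5}
It remains to bound $G$ from below.

\begin{proof}[Proof of Theorem \ref{thm.main}:]
\textbf{Step 1:} We complete the square in $\Lambda$. Let $e$ be a measurable unit vector field with $\xi=\sqrt\beta\,e$. Define
\begin{gather*}
Q_0=DA-A,\qquad Q_1=\nabla s-\nabla u,\qquad Q_2=\nabla^2u+a(\hat g-e\otimes e)+s(\hat g-\xi\otimes\xi),\\
\cQ=Q_0^2+2|Q_1|^2+|Q_2|^2,\qquad h=\av\cQ^{1/2}.
\end{gather*}
All of these vanish on the ball. Differentiating $\int p\dd\eta=1$ once gives $\av s=0$ and $\av{\nabla u}=0$. Differentiating twice gives
\[\av{Q_0}=Da-a-\av{s^2},\qquad\av{Q_1}=-\av{s\nabla u},\qquad\av{Q_2}=a(\hat g-e\otimes e)-F.\]
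Thus, at every point of $M$,
\begin{align}\label{eq.avg}
\av{s^2}\leq Da+h,\qquad|\av{s\nabla u}|\leq h,\qquad|f-ma|\leq\sqrt n\,h.
\end{align}
Since $\tr\nabla^2u=Lu-(n-2)w$, equation \eqref{eq.log} reads
\begin{align}\label{eq.trace}
X=\kappa^2-(Q_0+\tr Q_2)-(n-2)w+(1-\beta)s.
\end{align}
Here $(Q_0+\tr Q_2)^2\leq(n+1)\cQ$, $|w|\leq\sqrt X$ and $|s|\leq\sqrt X+\kappa$. Therefore
\begin{align}\label{eq.X}
X\leq C(n+\kappa)^2+C\sqrt{n\cQ}.
\end{align}

Expanding $|Q_2|^2$ and using \eqref{eq.curv}, we get
\begin{align*}
\Lambda\geq{}&\cQ+2(1-\beta)|\nabla u|^2-(n-2)w^2-(1-\beta)^2s^2\\
&+2a\big(\nabla^2u(e,e)+(n-2)w\big)+2s\big(\nabla^2u(\xi,\xi)+(n-2)w\big).
\end{align*}
The first bracket in the second line has average
\[-F(e,e)=-\av{w^2}-(1-\beta)F(e,e).\]
For the second bracket, write $\nabla^2u(\xi,\xi)=\xi w-\frac12\nabla\beta\cdot\nabla u$ and $\xi s=w+Q_1\cdot\xi$. The identity $\int\dv(psw\,\xi)\dd\mu=0$ then gives
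\[2\,\E\big[s\big(\nabla^2u(\xi,\xi)+(n-2)w\big)\big]=-\E\big[2sw^2+2w^2+2w\,Q_1\cdot\xi+4(1-\beta)sw+s\nabla\beta\cdot\nabla u\big].\]
To treat the cubic term, let $K$ be a large absolute constant. If $X\leq K^2(n+\kappa)^2$, then $|s|w^2\leq(K+1)(n+\kappa)w^2$. Otherwise \eqref{eq.X} gives $X^2\leq Cn\cQ$, so $|s|w^2\leq2X^{3/2}\leq C\cQ/K$. Fix $K$ and apply Young's inequality to the other terms containing $w$. We arrive at
\begin{align}\label{eq.key}
G\geq{}&\frac9{10}\E\cQ+2\int(1-\beta)f\dd\mu+\frac1Z\int_\Sigma(1-\chi)f\dd\sigma-C(n+\kappa)\E w^2\notag\\
&-2a\int(1-\beta)F(e,e)\dd\mu-2\,\E\big[(1-\beta)^2s^2\big]-\E[s\nabla\beta\cdot\nabla u].
\end{align}

\textbf{Step 2:} We show that
\begin{align}\label{eq.small}
G\geq-Cn\,\E w^2\qquad\text{for }\kappa\leq1.
\end{align}
By \eqref{eq.log} and \eqref{eq.Riccati},
\[Lu+|\nabla u|^2=Da-a-s^2-(m+2a)s-Q_0.\]
Integrating by parts, and using the Neumann condition and $\av s=0$, we get
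\[-\E[s\nabla\beta\cdot\nabla u]=\E\big[(1-\beta)\big(s^3+(m+2a)s^2+sQ_0-|\nabla u|^2-Q_1\cdot\nabla u\big)\big].\]
Insert this in \eqref{eq.key}. As $a\leq1/m$ and $F(e,e)\leq f$, it follows that
\begin{align*}
G+Cn\,\E w^2&\geq\frac9{10}\E\cQ+\E\Big[(1-\beta)\Big(\frac12|\nabla u|^2-Q_1\cdot\nabla u+s^3+(m-2)s^2+sQ_0\Big)\Big]\\
&\geq\frac{13}{20}\E\cQ+\E\big[(1-\beta)\big(s^3+(m-3)s^2\big)\big].
\end{align*}
The last integrand is negative only where $s<-(m-3)$. On that set \eqref{eq.trace} gives $\sqrt{(n+1)\cQ}+n|w|\geq A^2-1\geq0.99s^2$. Hence, on the same set,
\[s^3+(m-3)s^2\geq-\frac{s^4}{4(m-3)}\geq-\frac35\cQ-nw^2.\]
This proves \eqref{eq.small}.

\textbf{Step 3:} Let $\kappa\geq1$. Apply \eqref{eq.avg}, the bound $|\nabla\beta|\leq2|B|$ and Young's inequality to \eqref{eq.key}. This gives
\begin{align}\label{eq.large}
G\geq2mab+G_1-G_2-G_3,
\end{align}
where
\begin{align*}
G_1&=\frac12\int h^2\dd\mu+\frac1Z\int_\Sigma(1-\chi)f\dd\sigma\geq0,\\
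G_2&=C(n+\kappa)\E w^2+C\|B\|^2+C(n+Da)\int(1-\beta)^2\dd\mu,\\
G_3&=2a\int_{\{\beta<1/2\}}F(e,e)\dd\mu.
\end{align*}
We used here that $(1-\beta)F(e,e)\leq\av{w^2}$ where $\beta\geq\frac12$. By Lemma \ref{lem.Bessel},
\[\int_1^\infty\omega\dk\leq\frac{C\log n}{n^2},\qquad\int_1^\infty\omega\,Da\dk\leq C\int_0^\infty\frac{\dd a}{(n+a)^2}\leq\frac Cn.\]
Hence \eqref{eq.transfer} and Lemma \ref{lem.B} give $\int_1^\infty\omega G_2\dk\leq C\eps\log^2n$.

For $G_3$, recall that $\beta>0$ almost everywhere. Where $\kappa\leq n^2/\beta^2$, we use $\omega aF(e,e)\leq C$. Where $\kappa>n^2/\beta^2$, we use $F(e,e)=\av{w^2}/\beta\leq\sqrt\kappa\,\av{w^2}/n$. This gives
\[\int_1^\infty\omega G_3\dk\leq C\int_{\{\beta<1/2\}}\log\frac n\beta\dd\mu+\frac Cn\int_{n^2}^\infty\frac{\E w^2}{\sqrt\kappa}\dk.\]
The first term is at most $C\log n\int(\log\beta)^2\dd\mu$, and the second is at most $C\eps$. Altogether,
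\begin{align}\label{eq.errors}
\int_1^\infty\omega(G_2+G_3)\dk\leq C\eps\log^3n.
\end{align}

\textbf{Step 4:} We extract the gain from the strict convexity of the boundary:
\begin{align}\label{eq.gain}
G_1\geq cn^3\delta\qquad\text{for }n\leq\kappa\leq2n.
\end{align}
In this range $n/2\leq a\leq2n$, $F\leq Cn\hat g$ and $f\leq Cn^2$. Since $\av{\nabla u}=0$,
\[\nabla f=2\av{Q_2\nabla u}-2(\hat g-\xi\otimes\xi)\av{s\nabla u}+\av{|\nabla u|^2\nabla u}.\]
The last vector has length at most $C\sqrt n\,\av{X^2}^{1/2}$. By \eqref{eq.avg} and \eqref{eq.X}, we get $|\nabla f|\leq C(nh+n^{5/2})$.

Let $\zeta=(1-\frac{2f}{ma})_+$, so that $0\leq\zeta\leq1$ and $f\geq\frac{ma}2(1-\zeta)$. Where $\zeta>0$, \eqref{eq.avg} forces $h\geq cn^{3/2}$. Hence $|\nabla\zeta|^2+n\zeta^2\leq Cn^{-2}h^2$ almost everywhere. As $r\leq1$,
\[\mathcal D:=\int_M\big(|\nabla\zeta|_g^2+n\zeta^2\big)\dd v_g\leq\frac{CZ}{n^2}\int h^2\dd\mu.\]
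By \eqref{eq.Z}, $Z\leq2|M|$. So \eqref{eq.gain} will follow from
\begin{align}\label{eq.cap}
\mathcal D+\int_\Sigma(1-\chi)(1-\zeta)\geq\frac{\delta n|M|}{128}.
\end{align}
We may suppose $\mathcal D\leq\delta n|M|/128$. The divergence theorem for $\zeta^2\nabla_gV$ gives $\int_\Sigma\chi\zeta^2\leq2\mathcal D$, and \eqref{eq.Steklov} gives $\int_\Sigma(\zeta-\bar\zeta)^2\leq2\mathcal D$. Therefore $\bar\zeta^2n|M|\leq8\mathcal D$, and $\bar\zeta\leq\frac14$. By Chebyshev's inequality, the set $\{\zeta\geq\frac12\}\cap\Sigma$ has area at most $32\mathcal D\leq\delta|\Sigma|/4$. Now \eqref{eq.chi} yields $\int_\Sigma(1-\chi)(1-\zeta)\geq\frac38\delta|\Sigma|$, which proves \eqref{eq.cap}.

\textbf{Step 5:} Define $G_-$ for $\kappa\leq1$ as the right side of \eqref{eq.small}. For $\kappa>1$ put
\[G_-=2mab+cn^3\delta\,\mathbf 1_{[n,2n]}-G_2-G_3.\]
Then $G\geq G_-$ by \eqref{eq.small}, \eqref{eq.large} and \eqref{eq.gain}. Since $\int_0^1a\omega\dk\leq Cn^{-3}$, Lemma \ref{lem.Bessel} gives $2m\int_1^\infty a\omega\dk\geq\frac12$. With \eqref{eq.transfer} and \eqref{eq.errors}, we see that $\omega G_-$ is absolutely integrable and
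\[2\int_0^\infty\omega G_-\dk\geq b+cn\delta-C\eps\log^3n.\]
Lemmas \ref{lem.upper} and \ref{lem.lower} now give
\[\log\frac{n|M|}{|\mathbb{S}^m|}\leq-\Big(\frac12-\frac4{n-2}\Big)b-cn\delta+C\eps\log^3n\leq-(cn-C\log^3n)\,\eps.\]
By \eqref{eq.standing}, $\log\frac{|\Sigma|}{n|M|}=\log\frac1{1-\delta}\leq C\delta\log n$. Recall that $\eps\geq\delta$. For $n$ larger than an absolute constant $n_0$, we conclude that
\[\log\frac{|\Sigma|}{|\mathbb{S}^m|}\leq-cn\delta.\]

This proves the inequality under \eqref{eq.standing}. If $\delta=0$, then $M$ is the unit ball by Lemma \ref{lem.P}. If the second condition in \eqref{eq.standing} fails, then $|\Sigma|<e^{-n}|\mathbb{S}^m|$ by Lemma \ref{lem.thin}. So the inequality holds in every case, once $c\leq1$. Finally, $|M|=(1-\delta)|\Sigma|/n\leq|\mathbb{B}^n|$. Equality in the area bound or in the volume bound forces $\delta=0$, and then $M$ is isometric to $\mathbb{B}^n$.
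\end{proof}

\end{document}
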